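\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,left=2.3cm,right=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\sj}{\mathsf j}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Decay for the Vlasov--Maxwell system in $\R^2$]{Decay of large solutions to the relativistic Vlasov--Maxwell system in $\R^2$ and neutralization of the plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

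\begin{document}

\begin{abstract}
In this paper, we study the large time behavior of the relativistic Vlasov--Maxwell system in $\R^2$ for a neutral plasma with any number of species. For localized data of arbitrary size and without symmetry, we prove that the electromagnetic energy in every cone $|x|\le\theta t$, $\theta<1$, is $O((\ln t)^{-c})$, where $c>0$ is an absolute constant. As an application, the particle densities decay, and the velocity distributions of the positive and of the negative charge approach each other. In two dimensions the scaling multiplier gives no control of the electric field. We recover this control by a second multiplier, which is the Cauchy transform of a direction field built from the energy density of the solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We consider the relativistic Vlasov--Maxwell system for $N$ species of particles in the plane,
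\begin{equation}\label{VM}
\left\{\begin{aligned}
&\partial_tf_\alpha+\hat v\cdot\nabla_xf_\alpha+e_\alpha(E+B\hat v^\perp)\cdot\nabla_vf_\alpha=0,\qquad \alpha=1,\dots,N,\\
&\partial_tE=\nabla^\perp B-j,\qquad \partial_tB=\nabla^\perp\cdot E,\qquad \nabla\cdot E=\rho,\\
&\rho=\sum_\alpha e_\alpha\int_{\R^2}f_\alpha\,dv,\qquad j=\sum_\alpha e_\alpha\int_{\R^2}\hat vf_\alpha\,dv.
\end{aligned}\right.
\end{equation}
Here $t\ge0$, $x,v\in\R^2$ and $a^\perp=(a_2,-a_1)$. The species $\alpha$ has charge $e_\alpha\in\R$ and mass $m_\alpha>0$, and in any expression involving $f_\alpha$ we write $v^0=\sqrt{m_\alpha^2+|v|^2}$ and $\hat v=v/v^0$. The initial data satisfy
\begin{equation}\label{data1}
0\le f_{\alpha,0}\in C^1_c(\R^2\times\R^2),\qquad E_0,B_0\in C^2(\R^2),\qquad \nabla\cdot E_0=\rho|_{t=0},
\end{equation}
and, for some $\delta>0$,
\begin{equation}\label{data2}
|(E_0,B_0)(x)|+(1+|x|)|\nabla(E_0,B_0)(x)|\le C(1+|x|)^{-1-\delta}.
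\end{equation}
Condition \eqref{data2} forces the total charge to vanish, which in the plane is necessary for finite energy. The Coulomb field of any neutral distribution as in \eqref{data1} satisfies \eqref{data2} with $\delta=1$.

By a global classical solution we mean a $C^1$ solution for $t\geq0$ such that the $f_\alpha$ have compact support on bounded time intervals. Glassey--Schaeffer \cite{GSc} proved that such solutions exist for data of any size. (Their theorem is often quoted for one species. We take the solution as given and use none of their estimates.) The known bounds grow in time: Luk--Strain \cite{LS} obtained $\|(E,B)(t)\|_{L^\infty}\le Ce^{Ct^k}$. To our knowledge, it has remained open whether general solutions of \eqref{VM} disperse in any sense, even when the data are small.

The first goal of this paper is to answer this question. We show that the field energy leaves every cone which is narrower than the light cone, and that the velocity of the particles at $x$ becomes $x/t$.
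\begin{thm}\label{thm1}
There is an absolute constant $c>0$ such that every global classical solution of \eqref{VM}--\eqref{data2} satisfies, for $t\ge2$,
\begin{equation}\label{main}
\int_{|x|<t}\Big(1-\frac{|x|}t\Big)^{1/2}\big(|E|^2+B^2\big)dx+\sum_\alpha\iint\Big|\hat v-\frac xt\Big|^2f_\alpha\,dvdx\le C(\ln t)^{-c},
\end{equation}
where $C$ depends on the solution.
\end{thm}
The weight in \eqref{main} cannot be dropped, as free electromagnetic waves show. A version on hyperboloids, from which Theorem \ref{thm1} follows, is given in Theorem \ref{thmW}.

In three dimensions, multiplier identities for collisionless plasmas go back to Glassey--Strauss \cite{GSt1}. Illner--Rein \cite{IR} and Perthame \cite{Pe} proved decay for large solutions of the repulsive Vlasov--Poisson system. For the Vlasov--Maxwell system, small solutions were constructed by Glassey--Strauss \cite{GSt2}, and their asymptotics were determined by Bigorgne \cite{Bi}, Pankavich--Ben-Artzi \cite{PB} and Mattingly--Pankavich--Ben-Artzi \cite{MPB}. The last paper lists the behavior of large solutions as unsolved. Global regularity for large data and one species is the subject of the recent preprint \cite{OA}.

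In lower dimensions the force has longer range. In the plane, Dolbeault--Rein \cite{DR} obtained dispersion estimates for the Vlasov--Poisson system with one species, and Ben-Artzi--Morisse--Pankavich \cite{BMP} treated radial solutions of its classical and relativistic versions. These works have no magnetic field and use that all particles repel each other. On the line, Glassey--Pankavich--Schaeffer \cite{GPS1} proved that the electric field of a neutral electrostatic plasma with two species tends to zero. In \cite{GPS2} they showed that the charge density of a single species need not decay for the Vlasov--Maxwell system in one and one-half dimensions.

Our second goal is to describe the particles. For small solutions in three dimensions, positive and negative charges may escape with different velocity distributions, see \cite{Bi,PB,MPB}. In the plane this never happens.
\begin{thm}\label{thm2}
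Under the assumptions of Theorem \ref{thm1}, for every $\varphi\in C^1(\{|\xi|\le1\})$ and $t\ge2$,
\begin{equation}\label{neutral}
\Big|\sum_\alpha e_\alpha\iint\varphi(\hat v)f_\alpha(t,x,v)\,dvdx\Big|\le C\|\nabla\varphi\|_{L^\infty}(\ln t)^{-c/2}.
\end{equation}
Moreover, for every $1<q<3/2$ there is $c_q>0$, depending only on $q$, such that
\begin{equation}\label{density}
\sum_\alpha\Big\|\int f_\alpha(t,\cdot,v)\,dv\Big\|_{L^q(\R^2)}\le C(\ln t)^{-c_q}.
\end{equation}
\end{thm}
\begin{remark}
We do not claim that the logarithmic rate is optimal. Nor do we prove that the velocity distribution of each species converges. If it does, then by \eqref{neutral} the limit carries no net charge at any velocity.
\end{remark}

\underline{\it Ideas of the proof:} The argument combines two multipliers.

{\it The scaling multiplier}: The field $S=t\partial_t+x\cdot\nabla$ was introduced as a multiplier by Morawetz \cite{Mo}. We place its vertex in the past of the data, so that the associated energy is non-negative on the support of the solution, as Lai--Yin--Zhou \cite{LYZ} do for planar wave equations. We also divide it by $e^\tau=\sqrt{t^2-|x|^2}$, a normalization familiar from wave maps, see Sterbenz--Tataru \cite{ST}. After subtracting the rest mass, we get an energy $W(\tau)\geq0$ on the hyperboloids with
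\begin{equation}
W'=-K+O(e^{-\delta\tau}),\qquad W\simeq K+\|\sE\|_{L^2}^2.
\end{equation}
Here $\sE$ is the electric field seen by the observers $x/t=\text{const}$, and $K$ is the integral of the trace of the stress. In $n$ dimensions the trace of the electric stress is $\frac{n-2}2|\sE|^2$. Hence for $n=2$ the electric field is absent from $K$. Our main estimate is that, on average over unit intervals,
\begin{equation}\label{idea}
\|\sE\|_{L^2}^2\lesssim\tau K+\tau^{-1/960}.
\end{equation}
The factor $\tau$ is acceptable because $\int^\infty d\tau/\tau=\infty$.

{\it The Cauchy multiplier}: In complex notation, the electric stress acts on a vector field $Y$ as $-\re(\overline\sE^{\,2}\bar\partial Y)$. One would like to take $\bar\partial Y=\sE^2/|\sE|^2$, but we have no bound for the time derivative of this $Y$. We therefore proceed in two steps. First, by static multipliers on short time intervals, we show that at most times the net charge is small at every scale. This step is related to the concentration-cancellation of DiPerna--Majda \cite{DM}, and it uses the symmetrization of Delort \cite{De} and Schochet \cite{Sc}. It does not suffice, since about $\tau$ dyadic scales contribute to the energy. The remaining energy is that of concentrated clusters of charge, around which the field is radial. In the second step we let $\bar\partial Y$ be an average of the squared directions $(z-y)^2/|z-y|^2$, weighted by the energy density at $y$. The conservation of energy then controls $\partial_\tau Y$.

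The logical order of the paper is shown in the following chart.
\[
\begin{array}{c}
\fbox{scaling multiplier: $W'=-K+O(e^{-\delta\tau})$, Lemma \ref{lemW}}\\
\downarrow\\
\fbox{virial identity for the Coulomb field of the charge, Lemma \ref{lemvir}}\\
\downarrow\hspace{6.2cm}\downarrow\\
\fbox{small charge at every scale, Lemma \ref{lemQ}}\qquad\fbox{Cauchy multiplier, Lemmas \ref{lemdt} and \ref{lemalign}}\\
\downarrow\hspace{6.2cm}\downarrow\\
\fbox{estimate \eqref{idea} and $W\lesssim\tau^{-c}$, Theorem \ref{thmW}}\\
\downarrow\\
\fbox{Theorems \ref{thm1} and \ref{thm2}}
\end{array}
\]

\section{Preliminaries}
The letter $A$ denotes absolute constants, which may change from line to line. The constants $C$ and those implied by $\lesssim$ and $O(\cdot)$ may depend on the solution. We fix a smooth non-increasing function $\chi$ with $\chi(s)=1$ for $s\le1$ and $\chi(s)=0$ for $s\ge2$.

We may assume $0<\delta<1/2$. Choose $t_0>3$ such that the $f_{\alpha,0}$ vanish for $|x|\geq t_0-2$, and translate time so that the data are given at $t=t_0$. This translation is undone in Section \ref{secapp}. Let
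\[
S=t\partial_t+x\cdot\nabla,\qquad L_i=t\partial_i+x_i\partial_t,\quad i=1,2.
\]
The following lemma removes the tail of the field.
\begin{lem}\label{lemfree}
There is a finite energy solution $u$ of $\Box u=0$ such that the $f_\alpha$ and
\[
(E^c,B^c):=(E,B)-(\nabla^\perp u,\partial_tu)
\]
are supported in $\{|x|\le t-1\}$, the pair $(E^c,B^c)$ solves the Maxwell equations with sources $\rho,j$, and
\begin{equation}\label{free}
|Su|+|L_1u|+|L_2u|\lesssim t^{-\delta},\qquad |x|\le t,\quad t\ge t_0.
\end{equation}
\end{lem}
\emph{Proof.} For $|x|>t_0-2$ the field $E_0$ is divergence free, and by \eqref{data2} its flux through circles is zero. So it has a stream function there. After a cutoff we obtain $u_0\in C^3(\R^2)$ with $\nabla^\perp u_0=E_0$ for $|x|\ge t_0-1$. Let $u$ have the data $(u_0,B_0)$. Then $(\nabla^\perp u,\partial_tu)$ solves the source free Maxwell equations, and the support property follows from the finite speed of propagation.

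For $\Gamma\in\{S,L_1,L_2\}$, the function $\Gamma u$ is a free wave whose data $(g_0,g_1)$ satisfy
\[
(1+|y|)^{-1}|g_0|+|\nabla g_0|+|g_1|\lesssim(1+|y|)^{-1-\delta}.
\]
The integral of $(1+|y|)^{-1-\delta}$ over the circle $|y-x|=r$ is $O(|r-|x||^{-\delta})$. Hence, for $s=t-t_0\ge t/2$ and $|x|\le t$, Poisson's formula gives
\[
|\Gamma u(t,x)|\lesssim s^{-1/2}\int_0^s(s-r)^{-1/2}\big|r-|x|\big|^{-\delta}dr\lesssim t^{-\delta}.
\]
The remaining region is compact.\hfill$\Box$

We identify $\R^2$ with $\mathbb C$, so that $a\cdot b=\re(\bar ab)$ and $a\wedge b=\operatorname{Im}(\bar ab)$. Let $\D$ be the unit disc and
\[
\Omega(z)=\frac2{1-|z|^2}\ge2 .
\]
Note that $\Omega^{-1}$ is $1$-Lipschitz on $\D$. With $\bar\partial=\frac12(\partial_1+i\partial_2)$ and $\sigma(a)=\frac12|a|^2\mathrm{Id}-a\otimes a$, a direct calculation gives
\begin{equation}\label{sigma}
\sigma(a):\nabla Y=-\re\big(\bar a^2\,\bar\partial Y\big).
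\end{equation}
The Cauchy transform $\cC\psi(z)=\frac1\pi\int\frac{\psi(y)}{z-y}dy$ satisfies $\bar\partial\cC\psi=\psi$, and the following standard bounds.
\begin{lem}\label{lemC}
Let $\psi\in C^1_c(\D)$ with $|\psi|\le1$ and $|\nabla\psi|\le1/h$, where $0<h\le1/2$. Then
\[
|\cC\psi|\le A,\qquad|\nabla\cC\psi|\le A\ln(1/h).
\]
At distance at least $d>0$ from the support of $\psi$ we also have $|\nabla\cC\psi|\le A\ln(2+1/d)$.
\end{lem}
\emph{Proof.} The first bound is immediate. For the others, use $\partial_z\cC\psi=-\frac1\pi\,\mathrm{p.v.}\!\int\frac{\psi(y)}{(z-y)^2}dy$. In the region $|y-z|<h$ one may replace $\psi(y)$ by $\psi(y)-\psi(z)$, and then take absolute values.\hfill$\Box$

For a real function $g\in C_c^1(\D)$ we define its Coulomb field, its image field and the size of its multipole moments by
\[
G[g](z)=\frac1{2\pi}\int\frac{z-y}{|z-y|^2}g(y)dy,\quad H[g](z)=\frac1{2\pi}\nabla\!\int\ln|1-z\bar y|\,g(y)dy,\quad M[g]^2=\sum_{k\ge1}\Big|\int y^kg\,dy\Big|^2.
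\]
The field $G[g]$ is defined on $\R^2$ and $H[g]$ on $\overline\D$.
\begin{lem}\label{lemG}
Write $G=G[g]$, $H=H[g]$ and $M=M[g]$. For every Lipschitz vector field $Y$ on $\D$,
\begin{equation}\label{sym1}
\int gG\cdot Y\,dz=\frac1{4\pi}\re\iint\frac{Y(y)-Y(y')}{y-y'}g(y)g(y')\,dydy'.
\end{equation}
If $Y=\cC\psi$ with $\psi\in C^1_c(\R^2)$, then
\begin{equation}\label{sym2}
\int\bar G^2\psi\,dz=-\frac1{4\pi}\iint\frac{Y(y)-Y(y')}{y-y'}g(y)g(y')\,dydy'.
\end{equation}
The image field satisfies
\begin{equation}\label{image}
|H|\le\Omega\|g\|_{L^1},\qquad|H|\le\Omega^{1/2}M,\qquad\|H\|_{L^2(\D)}\le M,\qquad\int gH\cdot z\,dz=-\frac{M^2}{2\pi}.
\end{equation}
Finally, $G+H$ is a gradient with divergence $g$, and it is tangent to $\partial\D$ if $\int g=0$.
\end{lem}
\emph{Proof.} Identity \eqref{sym1} follows by exchanging the two variables of integration. For \eqref{sym2}, use $\bar G=\frac1{2\pi}\int\frac{g(y)}{z-y}dy$ and
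\[
\frac1{(z-y)(z-y')}=\frac1{y-y'}\Big(\frac1{z-y}-\frac1{z-y'}\Big).
\]
All of \eqref{image} is read off from
\[
\overline{H(z)}=-\frac1{2\pi}\int\frac{\bar y\,g(y)}{1-z\bar y}dy=-\frac1{2\pi}\sum_{k\ge1}z^{k-1}\int\bar y^kg\,dy.
\]
For $|z|=1$ we have $\re\big(\frac z{z-y}-\frac{z\bar y}{1-z\bar y}\big)=1$, so that $(G+H)\cdot z=\frac1{2\pi}\int g$.\hfill$\Box$

\section{Morawetz type energy}
In this section we derive the basic identities on hyperboloids. We use the coordinates
\begin{equation}
t=e^\tau(\Omega-1),\qquad x=e^\tau\Omega z,\qquad\tau\ge\ln t_0,\quad z\in\D.
\end{equation}
Then $t^2-|x|^2=e^{2\tau}$, the Minkowski metric is $\mathbf g=e^{2\tau}(-d\tau^2+\Omega^2|dz|^2)$, and
\[
\bn=e^{-\tau}\partial_\tau=\frac{S}{\sqrt{t^2-|x|^2}},\qquad\be_i=e^{-\tau}\Omega^{-1}\partial_{z_i}
\]
is an orthonormal frame. Since $t-|x|=e^\tau\frac{1-|z|}{1+|z|}$, we have $\Omega\le2e^\tau$ on the support of $f_\alpha,E^c,B^c$. Up to Section \ref{secapp}, the symbol $\nabla$ refers to $z$, and integrals and norms are taken over $\D$ with Lebesgue measure unless stated otherwise.

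Define $\sE,\sB$ by
\[
E^c_i\,dx^i\wedge dt+B^c\,dx^1\wedge dx^2=e^\tau\big(\sE_i\,dz^i\wedge d\tau+\Omega\sB\,dz^1\wedge dz^2\big).
\]
They are $e^\tau\Omega$ times the components of the field in our frame. Write the momentum of a particle as $v^0\partial_t+v^i\partial_{x_i}=w^0\bn+w^i\be_i$, so that $w^0=\sqrt{m_\alpha^2+|w|^2}$ and $dv/v^0=dw/w^0$. For a function $\phi$ of $\alpha$ and $w$ we put
\[
[\phi]=e^{2\tau}\Omega^2\sum_\alpha\int\phi f_\alpha\,dw.
\]
We shall use the densities of number, charge, current, energy, momentum and pressure,
\begin{gather*}
\nu=[1],\qquad\varrho=[e_\alpha],\qquad\sj=[e_\alpha w/w^0],\qquad\varepsilon=\tfrac12(|\sE|^2+\sB^2)+[w^0],\\
\sP=\sB\sE^\perp+[w],\qquad\Pi=\tfrac12\sB^2\mathrm{Id}+[w\otimes w/w^0],\qquad p=\operatorname{tr}\Pi=\sB^2+[|w|^2/w^0].
\end{gather*}
They are $C^1$ and compactly supported in $\D$. Since the masses are positive, the Cauchy--Schwarz inequality gives
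\begin{equation}\label{point}
|\varrho|+|\sj|\lesssim\nu\lesssim\varepsilon,\qquad p\le2\varepsilon,\qquad|\sP|^2\le2\varepsilon p,\qquad|\sj|\lesssim[|w|/w^0]\lesssim(\nu p)^{1/2}.
\end{equation}

\begin{lem}\label{lemlaws}
The following equations hold:
\begin{gather}
\nabla\cdot\sE=\varrho,\qquad\partial_\tau\sE=\nabla^\perp(\sB/\Omega)-\sj/\Omega,\qquad\Omega(\partial_\tau\sB+\sB)=\nabla^\perp\cdot\sE,\label{max}\\
\partial_\tau[\phi]+\nabla\cdot\big(\Omega^{-1}[\phi w/w^0]\big)=0\quad\text{if $\phi$ depends only on $\alpha$},\label{cont}\\
\partial_\tau\varepsilon+\nabla\cdot(\sP/\Omega)=-p+O(e^{-\delta\tau}\nu).\label{en}
\end{gather}
Moreover, for every $C^1$ vector field $Y(\tau,z)$,
\begin{equation}\label{mom}
\frac d{d\tau}\int\Omega\sP\cdot Y=\int\Big\{\Omega\sP\cdot(\partial_\tau Y-Y)+(\sigma(\sE)+\Pi):\nabla Y+p\,\Omega z\cdot Y+O(e^{-\delta\tau}\nu\Omega|Y|)\Big\}.
\end{equation}
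\end{lem}
\emph{Proof.} The two-form defining $\sE,\sB$ is closed, which is the third equation in \eqref{max}. Its dual one-form is
\[
B^cdt+E_1^cdx^2-E^c_2dx^1=\Omega^{-1}\sB\,d\tau+\sE_1dz^2-\sE_2dz^1.
\]
The differential of this form is the current $\varrho\,dz^1\wedge dz^2-\Omega^{-1}d\tau\wedge(\sj_1dz^2-\sj_2dz^1)$, which gives the other two equations. Equation \eqref{cont} says that the currents $N_\alpha^\mu=\int v^\mu f_\alpha\,dv/v^0$ are divergence free.

Let $\mathbf T$ be the sum of the energy-momentum tensor of $(E^c,B^c)$ and that of the particles, $\sum_\alpha\int v^\mu v^\lambda f_\alpha\,dv/v^0$. Its components in our frame, multiplied by $e^{2\tau}\Omega^2$, are $\varepsilon$, $\sP$ and $\sigma(\sE)+\Pi$. Its divergence is the Lorentz force exerted on the particles by the free field $(\nabla^\perp u,\partial_tu)$. The frame components of that field are, up to sign, $\bn u,\be_1u,\be_2u$. The $L_i$ are tangent to the hyperboloids and have Gram matrix $t^2\delta_{ik}-x_ix_k\ge e^{2\tau}\delta_{ik}$. Hence $e^\tau\be_i$ is a combination of $L_1,L_2$ with bounded coefficients, and by \eqref{free} these components are $O(e^{-(1+\delta)\tau})$. The volume element is $e^{3\tau}\Omega^2d\tau dz$, so the force per unit $d\tau dz$ is $O(e^{-\delta\tau}\nu)$.

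We now compute the divergence of the contraction of $\mathbf T$ with a vector field. For the field $\bn$, the tensor $\frac12\mathcal L_\bn\mathbf g$ is $e^{-\tau}$ times the metric of the hyperboloid. Since $\operatorname{tr}\sigma=0$, this gives \eqref{en}. For the field $Y^i\partial_{z_i}$, the flux through the hyperboloid is $e^\tau\int\Omega\sP\cdot Y$, and
\[
\tfrac12\mathcal L_Y\mathbf g=e^{2\tau}\Omega^2\big(\partial_\tau Y^i\,d\tau dz^i+\partial_kY^i\,dz^kdz^i+(Y\cdot\nabla\ln\Omega)|dz|^2\big).
\]
As $\nabla\ln\Omega=\Omega z$, this gives \eqref{mom}.\hfill$\Box$

We define the Morawetz type energy and its dissipation by
\begin{equation}
W(\tau)=\int\Big\{\tfrac12(|\sE|^2+\sB^2)+[w^0-m_\alpha]\Big\}dz,\qquad K(\tau)=\int p\,dz.
\end{equation}
\begin{lem}\label{lemW}
We have
\begin{equation}\label{W}
W'=-K+O(e^{-\delta\tau}),\qquad\tfrac12K\le W-\tfrac12\|\sE\|_{L^2}^2\le K.
\end{equation}
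In particular,
\begin{equation}\label{L1}
W+K+\|\varepsilon\|_{L^1}\lesssim1,\qquad\|\sP\|_{L^1}+\|\sj\|_{L^1}+\big\|[|w|/w^0]\big\|_{L^1}\lesssim K^{1/2}.
\end{equation}
\end{lem}
\emph{Proof.} By \eqref{cont}, $\int\nu$ and $\int[m_\alpha]$ are constant, so the first relation follows from \eqref{en}. The second follows from $w^0-m_\alpha=|w|^2/(w^0+m_\alpha)$. Then \eqref{L1} follows from \eqref{W} and \eqref{point}.\hfill$\Box$

The conservation of the usual energy controls the region near $\partial\D$.
\begin{lem}\label{lemweight}
For all $\Lambda\ge1$,
\begin{gather}
\int\min(\Omega,\Lambda)\big(\nu+|\sE|^2\big)dz\lesssim1+\Lambda K,\label{tight}\\
\int\Omega^{1/2}\nu\,dz\lesssim1,\qquad\|\nu\|_{L^{3/2}}\lesssim e^{4\tau/3}.\label{nu}
\end{gather}
\end{lem}
\emph{Proof.} The flux of the usual energy of $(f_\alpha,E,B)$ through a compact piece of a hyperboloid is at most the initial energy. The same holds for the free field. The electromagnetic flux is a non-negative quadratic form in the field, so the flux of $(E^c,B^c)$ is bounded as well. Since $\partial_t=(\Omega-1)\bn-\Omega z^i\be_i$, this means
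\[
\int\Big\{\tfrac12(\Omega-1)(|\sE|^2+\sB^2)+\Omega\sB\,z\cdot\sE^\perp+[v^0]\Big\}dz\lesssim1.
\]
As $\Omega|z|\le\Omega-1$, we obtain $\int\Omega(|\sE|-|\sB|)^2+\int[v^0]\lesssim1$. Together with $\int\sB^2\le K$, this proves \eqref{tight} for $\sE$.

Apply the triangle inequality in the hyperbolic plane to the unit timelike vectors $\partial_t$, $(v^0,v)/m_\alpha$ and $\bn$. It gives $\Omega-1\le2v^0w^0/m_\alpha^2$. Hence $\Omega\lesssim v^0$ if $|w|\le m_\alpha$, while $1\lesssim|w|^2/w^0$ otherwise. This proves \eqref{tight} for $\nu$. It also shows $\Omega^{1/2}\lesssim v^0+w^0$, which is the first bound in \eqref{nu}.

Finally, $f_\alpha$ is bounded, so $\int f_\alpha dw\lesssim R^2+R^{-1}\int w^0f_\alpha dw$ for all $R>0$. Optimizing in $R$, we get $\nu\lesssim(e^{2\tau}\Omega^2)^{1/3}\varepsilon^{2/3}\lesssim e^{4\tau/3}\varepsilon^{2/3}$.\hfill$\Box$

The electric part of $W$ is estimated by the following proposition, in which $J_k=[T-k,T+k]$.
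\begin{prop}\label{propE}
For all sufficiently large $T$,
\begin{equation}\label{key}
\int_{J_1}\|\sE\|_{L^2}^2\,d\tau\le AT\int_{J_5}K\,d\tau+CT^{-1/960}.
\end{equation}
\end{prop}
Its proof takes up the next three sections. The left side of \eqref{key} is bounded uniformly in $T$. We may therefore assume throughout that
\begin{equation}\label{small}
\int_{J_5}K\,d\tau\lesssim T^{-1}.
\end{equation}

\section{Reduction to electrostatics}
Let $G=G[\varrho]$, $H=H[\varrho]$ and $V=\sE-G-H$. Since $\sE$ has compact support, $\int\varrho=0$, and $G$ is the orthogonal projection of $\sE$ onto the gradients in $L^2(\R^2)$. Thus
\begin{equation}\label{GL2}
\|G\|_{L^2(\R^2)}\le\|\sE\|_{L^2}\lesssim1.
\end{equation}
We first show that the transversal part $V$ is small.
\begin{lem}\label{lemV}
We have $\|V\|_{L^2}\le\|\sE\|_{L^2}$ and $\int_{J_4}\|V\|_{L^2}^2d\tau\lesssim T^{-1/4}$.
\end{lem}
\emph{Proof.} Let $a\in H^1_0(\D)$ solve $\Delta a=\Omega\sB$. Hardy's inequality $\|\Omega a\|_{L^2}\le A\|\nabla a\|_{L^2}$ gives $\|a\|_{H^1}\lesssim\|\sB\|_{L^2}$. Since $\Delta(a/\Omega)=\sB-2z\cdot\nabla a-2a$, elliptic regularity gives $\|a/\Omega\|_{H^2}\lesssim\|\sB\|_{L^2}$. Therefore
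\begin{equation}\label{a}
\|\nabla a\|_{L^2}+\|\Omega^{-1}\nabla a\|_{H^1}\lesssim K^{1/2}.
\end{equation}

By Lemma \ref{lemG}, $V$ is divergence free and tangent to $\partial\D$, so it is orthogonal to $G+H$. This gives the first claim. By \eqref{max}, $\nabla^\perp\cdot V=\Delta(\partial_\tau a+a)$, whence $V=\nabla^\perp(\partial_\tau a+a)$. Using \eqref{max} again, we get
\begin{equation}\label{equi}
\|V\|_{L^2}^2=\int\sE\cdot V=\Big(\frac d{d\tau}+1\Big)\underbrace{\int\sE\cdot\nabla^\perp a}_{I_1}+\int\sB^2+\underbrace{\int\sj\cdot\Omega^{-1}\nabla^\perp a}_{I_2}.
\end{equation}
By \eqref{a}, $|I_1|\lesssim K^{1/2}$. For $I_2$ we use the Sobolev inequality $\|g\|_{L^q}\le A\sqrt q\|g\|_{H^1}$ with $q=T\geq6$. For $\tau\in J_5$, \eqref{L1} and \eqref{nu} give
\[
\|\sj\|_{L^{T/(T-1)}}\le\|\sj\|_{L^1}^{1-3/T}\|\sj\|_{L^{3/2}}^{3/T}\lesssim K^{1/4}.
\]
Hence $|I_2|\lesssim T^{1/2}K^{3/4}$. Integrate \eqref{equi} against a cutoff which equals $1$ on $J_4$ and is supported in $J_5$. The result follows from \eqref{small} and H\"older's inequality.\hfill$\Box$

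From now on we set
\[
\Lambda=T^{1/16},\qquad\zeta=\chi(\Omega/\Lambda),\qquad\varrho_1=\zeta\varrho,\qquad\varrho_2=(1-\zeta)\varrho,\qquad M=M[\varrho_1].
\]
Note that $|\nabla\zeta|\le A\Lambda$. The error terms will be measured by
\[
\cR_0=\Lambda^{-1}+\Lambda K^{1/2}+\Lambda\|V\|_{L^2},\qquad\cR=\cR_0+M.
\]
By \eqref{L1}, \eqref{small} and Lemma \ref{lemV},
\begin{equation}\label{R0}
\Lambda K+\Lambda^{-1}(1+\Lambda K)^2\lesssim\cR_0,\qquad\int_{J_4}\cR_0\,d\tau\lesssim T^{-1/16}.
\end{equation}
For a vector field $Y\in C^1(J_5\times\overline\D)$ let
\[
\mathcal I_Y=\int\zeta\Omega\,\sP\cdot Y\,dz,\qquad\|Y\|_*=\|Y\|_{L^\infty}+\|\bar\partial Y\|_{L^\infty}+\Lambda^{-1}\|\nabla Y\|_{L^\infty(\Omega\ge\Lambda)}.
\]
\begin{lem}\label{lemvir}
For $\tau\in J_5$ we have $|\mathcal I_Y|\lesssim\cR_0\|Y\|_{L^\infty}$ and
\begin{equation}\label{vir}
\Big|\int\varrho G\cdot Y-\frac d{d\tau}\mathcal I_Y\Big|\le\int\zeta\Omega|\sP||\partial_\tau Y|+AK\|\nabla Y\|_{L^\infty}+C\cR\|Y\|_*.
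\end{equation}
Moreover,
\begin{equation}\label{R}
\int_{J_3}M^2d\tau\lesssim T^{-1/16},\qquad\int_{J_3}\cR\,d\tau\lesssim T^{-1/32}.
\end{equation}
\end{lem}
\emph{Proof.} The bound for $\mathcal I_Y$ follows from \eqref{L1}. Apply \eqref{mom} to $\zeta Y$. Since $\Omega\le2\Lambda$ on the support of $\zeta$, and $e^{-\delta\tau}\Lambda\lesssim\Lambda^{-1}$, we get
\begin{equation}\label{vir1}
\frac d{d\tau}\mathcal I_Y=\int\sigma(\sE):\nabla(\zeta Y)+\int\zeta\Omega\sP\cdot\partial_\tau Y+\int\zeta\,\Pi:\nabla Y+O(\cR_0\|Y\|_*).
\end{equation}
By \eqref{sigma}, replacing $\sE$ by $G+H$ in the first integral costs $O(\|V\|_{L^2}\|\bar\partial(\zeta Y)\|_{L^\infty})=O(\cR_0\|Y\|_*)$. As $G+H$ is a gradient, $\nabla\cdot\sigma(G+H)=-\varrho(G+H)$. Thus
\[
\int\sigma(G+H):\nabla(\zeta Y)=\int\varrho G\cdot Y+\int\varrho_1H[\varrho_1]\cdot Y+\underbrace{\int\varrho_1H[\varrho_2]\cdot Y}_{I_3}-\underbrace{\int\varrho G\cdot(1-\zeta)Y}_{I_4}.
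\]
By \eqref{image} and \eqref{tight},
\[
|I_3|\lesssim\|Y\|_{L^\infty}\|\varrho_2\|_{L^1}\int\zeta\Omega\nu\lesssim\Lambda^{-1}(1+\Lambda K)^2\|Y\|_*.
\]
For $I_4$, put $X=(1-\zeta)Y$. We claim that
\[
\frac{|X(y)-X(y')|}{|y-y'|}\lesssim\Lambda^{-1}\min(\Omega(y),\Lambda)\min(\Omega(y'),\Lambda)\|Y\|_*.
\]
Indeed, we may assume $\Omega(y)\ge\Lambda$. If $\Omega(y')\ge\Lambda/2$, we use $\|\nabla X\|_{L^\infty}\lesssim\Lambda\|Y\|_*$. Otherwise we use $|y-y'|\ge\Omega(y')^{-1}-\Omega(y)^{-1}\ge\frac12\Omega(y')^{-1}$. Now \eqref{sym1} and \eqref{tight} show that $I_4$ obeys the same bound as $I_3$. By \eqref{R0}, we have proved
\begin{equation}\label{vir2}
\int\sigma(\sE):\nabla(\zeta Y)=\int\varrho G\cdot Y+\int\varrho_1H[\varrho_1]\cdot Y+O(\cR_0\|Y\|_*).
\end{equation}
By \eqref{image} and \eqref{nu}, the second integral on the right is $O(M\|Y\|_{L^\infty})$. This gives \eqref{vir}.

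Next take $Y=z$. By \eqref{sym1}, $\int\varrho G\cdot z=\frac1{4\pi}(\int\varrho)^2=0$. So \eqref{vir1}, \eqref{vir2} and \eqref{image} yield
\[
\frac{M^2}{2\pi}=-\frac d{d\tau}\mathcal I_z+O(\cR_0).
\]
Integrating against a cutoff which equals $1$ on $J_3$ and is supported in $J_4$, and using \eqref{R0}, we obtain \eqref{R}.\hfill$\Box$

\section{Smallness of the charge at every scale}
The net charge in discs is measured by the scale invariant quantity
\begin{equation}
Q(\tau)=\sup_{z_1\in\R^2,\ 0<R\le8}\ \frac1R\int_{B(z_1,R)}|G(\tau,z)|\,dz.
\end{equation}
By \eqref{GL2}, $Q\lesssim1$.
\begin{lem}\label{lemQ}
We have $\int_{J_2}Q^{1/2}d\tau\lesssim T^{-1/960}$.
\end{lem}
\emph{Proof.} Fix $\tau_0\in J_2$ and let $\cR^*=\sup_{0<s\le1}s^{-1}\int_{\tau_0}^{\tau_0+s}\cR\,d\tau$. We shall prove
\begin{equation}\label{Qpt}
Q(\tau_0)^{15}\lesssim\cR^*.
\end{equation}
This is enough, since the weak type $(1,1)$ maximal inequality and \eqref{R} give
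\[
\int_{J_2}(\cR^*)^{1/30}d\tau_0\lesssim\Big(\int_{J_3}\cR\,d\tau\Big)^{1/30}\lesssim T^{-1/960}.
\]

$\bullet$ \emph{Choice of a point.} Write $Q=Q(\tau_0)$ and assume $Q>0$. Choose $z_1$ and $R\le8$ with $\int_{B(z_1,R)}|G(\tau_0)|\ge QR/2$. The part of this disc where $|G(\tau_0)|\ge Q/(4\pi R)$ contributes at least $QR/4$ to the integral. By \eqref{GL2}, its measure is $\gtrsim Q^2R^2$. On the other hand, the maximal function of $\nu(\tau_0)$, extended by zero, exceeds $L/R^2$ only on a set of measure $O(R^2/L)$. Take $L=C_1Q^{-2}\geq1$ with $C_1$ large. Then there is $z_0\in\R^2$ with
\begin{equation}\label{z0}
|G(\tau_0,z_0)|\ge\frac Q{4\pi R},\qquad\int_{B(z_0,s)}\nu(\tau_0)\le\frac{\pi Ls^2}{R^2}\quad\text{for all }s>0.
\end{equation}
Summing over dyadic annuli, and using $\|\nu\|_{L^1}\lesssim1$ outside $B(z_0,RL^{-1/2})$, we get
\begin{equation}\label{z0b}
\int_{B(z_0,s)}\frac{\nu(\tau_0,y)}{|y-z_0|}dy\lesssim\frac{Ls}{R^2},\qquad\int\frac{\nu(\tau_0,y)}{|y-z_0|}dy\lesssim\frac{L^{1/2}}R.
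\end{equation}
Let $\lambda=c_1Q^5$ and $r=\lambda R$, where $c_1>0$ is a small constant chosen after $C_1$. If $\cR^*\ge\lambda^3$, then \eqref{Qpt} holds. So we assume $\cR^*\le\lambda^3$.

$\bullet$ \emph{The field on a short time interval.} Let $\eta(y)=\chi(|y-z_0|/2r)$ and split
\[
G=G_n+G_f,\qquad G_n=G[\eta\varrho],\qquad G_f=G[(1-\eta)\varrho].
\]
The function $\bar G_f$ is holomorphic in $B(z_0,2r)$. By \eqref{z0b}, $|G_n(\tau_0,z_0)|\lesssim L\lambda/R$. Hence, for small $c_1$,
\begin{equation}\label{far0}
|G_f(\tau_0,z_0)|\ge\frac Q{8\pi R},\qquad\sup_{B(z_0,r)}|G_f(\tau_0)|\lesssim\frac{L^{1/2}}R.
\end{equation}
Let $\tau\in J=[\tau_0,\tau_0+R/8]$. By \eqref{cont} and \eqref{L1}, the fluxes of $\nu$ and $\varrho$ have norm $O(R\cR^*)=O(R\lambda^3)$ in $L^1(J\times\D)$. We have $|\nabla\eta|\lesssim r^{-1}$, and for $z\in B(z_0,r)$ the kernel of $G_f$ has $y$-gradient $O(r^{-2})$. It follows that
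\begin{equation}\label{far1}
\int\eta\,\nu(\tau)\lesssim L\lambda^2,\qquad\sup_{B(z_0,r)}|G_f(\tau)-G_f(\tau_0)|\lesssim\frac\lambda R.
\end{equation}

$\bullet$ \emph{A static multiplier.} Let $\psi(z)=\vartheta\chi(2|z-z_0|/r)$, where $|\vartheta|=1$ and $\vartheta\bar G_f(\tau_0,z_0)^2>0$, and let $Y=\cC\psi$. By Lemma \ref{lemC} and scaling, $|Y|\lesssim r$ and $|\nabla Y|\lesssim1$. For $\tau\in J$ we write
\[
\int_{\R^2}\bar G^2\psi=\underbrace{\int_{\R^2}\bar G_f^2\psi}_{l_1}+\underbrace{2\int_{\R^2}\bar G_f\bar G_n\psi}_{l_2}+\underbrace{\int_{\R^2}\bar G_n^2\psi}_{l_3}.
\]
By the mean value property, $l_1=\bar G_f(\tau,z_0)^2\int_{\R^2}\psi$. So \eqref{far0} and \eqref{far1} give $\re l_1\gtrsim\lambda^2Q^2$ for small $c_1$. Next, $\|G_n\|_{L^1(B(z_0,r))}\lesssim r\int\eta\nu$, whence $|l_2|\lesssim L^{3/2}\lambda^3$. Finally, \eqref{sym2} gives $|l_3|\lesssim(\int\eta\nu)^2\lesssim L^2\lambda^4$. Since $L^{3/2}\lambda+L^2\lambda^2\lesssim c_1Q^2$, we can fix $c_1$ so that, by \eqref{sym1} and \eqref{sym2},
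\[
-\int\varrho G\cdot Y=\re\int_{\R^2}\bar G^2\psi\gtrsim\lambda^2Q^2,\qquad\tau\in J.
\]
By Lemma \ref{lemvir}, the left side equals $-\frac d{d\tau}\mathcal I_Y+O(\cR)$, and $|\mathcal I_Y|\lesssim r\cR$. Integrate against a function $\theta\ge0$ supported in $J$ with $\int\theta=1$ and $R\theta+R^2|\theta'|\le A$. We obtain $\lambda^2Q^2\lesssim\cR^*$, that is, $Q^{12}\lesssim\cR^*$. As $Q\lesssim1$, this proves \eqref{Qpt}.\hfill$\Box$

\section{Energy estimates}
\subsection{The Cauchy multiplier}
Let $\tau\in J_2$, and put
\[
h=e^{-4T},\qquad\jb z=(|z|^2+h^2)^{1/2},\qquad\omega_y(z)=\frac{z-y}{\jb{z-y}}.
\]
Let $\mu$ be the measure $(\varepsilon(\tau,y)+1)dy$ on $\D$. Its total mass is bounded, and $|\varrho|dy\lesssim d\mu$. For $z\in\D$ we define
\begin{equation}\label{psi}
U(z)=\int\frac{d\mu(y)}{\jb{z-y}^{1/2}},\qquad\psi(z)=\frac1{U(z)}\int\omega_y(z)^2\frac{d\mu(y)}{\jb{z-y}^{1/2}}.
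\end{equation}
Clearly $U\ge1$, $|\psi|\le1$ and $|\nabla\psi|\le A/h$. We shall often use that
\begin{equation}\label{Ulow}
U(z)\ge(5R)^{-1/2}\mu(B(y,R))\qquad\text{if }R\ge h\text{ and }|z-y|\le3R.
\end{equation}
Our multiplier is
\begin{equation}\label{Y}
Y=\cC(\zeta_0\psi),\qquad\zeta_0=\chi(4\Omega/\Lambda).
\end{equation}
The support of $\zeta_0$ has distance at least $1/\Lambda$ from $\{\Omega\ge\Lambda\}$. Hence Lemma \ref{lemC} gives
\begin{equation}\label{Ybd}
\|Y\|_*\le A,\qquad\|\nabla Y\|_{L^\infty}\le AT.
\end{equation}

\begin{lem}\label{lemdt}
The multiplier \eqref{Y} satisfies $\int\zeta\Omega|\sP||\partial_\tau Y|\le ATK+C\cR$.
\end{lem}
\emph{Proof.} By \eqref{en} and \eqref{point}, $\partial_\tau\varepsilon=-\nabla\cdot(\sP/\Omega)+O(\varepsilon)$. Differentiating \eqref{psi} and integrating by parts, we get
\[
|\partial_\tau\psi(z)|\le\frac A{U(z)}\int\frac{|\sP(y)|\,dy}{\Omega(y)\jb{z-y}^{3/2}}+C.
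\]
The constant $C$ contributes $O(\Lambda\|\sP\|_{L^1})=O(\cR)$. The other term contributes at most
\[
A\iint\zeta(y')\frac{\Omega(y')}{\Omega(y)}k(y,y')|\sP(y)||\sP(y')|\,dydy',\qquad k(y,y')=\int_\D\frac{dz}{|z-y'|\jb{z-y}^{3/2}U(z)}.
\]
For $y'$ in the support of $\zeta$ we have $\Omega(y')/\Omega(y)\le1+2\Lambda|y-y'|$. Since $U\ge1$, we have $k\le A|y-y'|^{-1/2}$, so the part containing $\Lambda|y-y'|$ is $O(\Lambda\|\sP\|_{L^1}^2)=O(\cR)$. By \eqref{point},
\[
|\sP(y)||\sP(y')|\le p(y)\varepsilon(y')+\varepsilon(y)p(y').
\]
It therefore remains to prove
\begin{equation}\label{schur}
\sup_y\int k(y,y')\,d\mu(y')+\sup_{y'}\int k(y,y')\,d\mu(y)\le AT.
\end{equation}

Let $d=\jb{y-y'}\in[h,3]$, and let $y_*$ be either of the points $y,y'$. We have
\[
\int_{|z-y|\le2d}\frac{dz}{|z-y'|\jb{z-y}^{3/2}}\le Ad^{-1/2},
\]
and in this region \eqref{Ulow} applies with center $y_*$ and any $R\in[d,2d]$. On a circle $|z-y|=R\ge2d$ we have $R/2\le|z-y'|\le2R$, and \eqref{Ulow} applies with center $y_*$ and this $R$. Altogether,
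\[
k(y,y')\le A\int_d^6\frac{dR}{R\,\mu(B(y_*,R))}.
\]
Integrate in the other variable with respect to $\mu$. By Fubini's theorem the result is at most $A\int_h^6dR/R\le AT$, which is \eqref{schur}.\hfill$\Box$

The next lemma shows that $\psi$ is aligned with $G^2$, up to an error which does not grow with the number of scales.
\begin{lem}\label{lemalign}
We have
\[
\int\zeta_0|G|^2\le\re\int\bar G^2\zeta_0\psi+C\big(Q^{1/2}+e^{-T}\big).
\]
\end{lem}
\emph{Proof.} Since $\re(\bar G^2\omega^2)=|G|^2|\omega|^2-2(G\wedge\omega)^2$, we have
\begin{equation}\label{defect}
|G|^2-\re(\bar G^2\psi)=|G|^2\underbrace{\frac1U\int\frac{h^2\,d\mu(y)}{\jb{z-y}^{5/2}}}_{\beta}+\frac2U\int(G\wedge\omega_y)^2\frac{d\mu(y)}{\jb{z-y}^{1/2}}.
\end{equation}
Both terms are non-negative, and we estimate their integrals over $\D$. We have $0\le\beta\le1$ and $\int\beta\lesssim h^{3/2}$. By the Hardy--Littlewood--Sobolev inequality and \eqref{nu},
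\[
\int|G|^2\beta\le\|G\|_{L^6}^2\|\beta\|_{L^{3/2}}\lesssim e^{8T/3}h\le e^{-T}.
\]

For the second term write $G=G_0+\sum_rG_r$, where $r$ runs over $2h,4h,8h,\dots$. Here $G_0$ and $G_r$ are obtained by inserting the factors
\[
\chi(|z-y'|/h)\qquad\text{and}\qquad\chi(|z-y'|/r)-\chi(2|z-y'|/r)
\]
in the integral $G(z)=\frac1{2\pi}\int\frac{z-y'}{|z-y'|^2}\varrho(y')dy'$. For $z\in\D$ only $r\le4$ occurs. By Young's inequality, $\|G_0\|_{L^2}^2\lesssim h^{4/3}\|\nu\|_{L^{3/2}}^2\lesssim e^{-T}$. So we may replace $G$ by $\sum_rG_r$ in the second term of \eqref{defect}.

There are two bounds for $G_r$. Using $\varrho=\nabla\cdot G$ and integrating by parts, we get $|G_r|\lesssim Q/r$. By \eqref{Ulow}, $|G_r|\lesssim r^{-1}\mu(B(z,2r))\lesssim Ur^{-1/2}$. Taking the geometric mean and summing, we find
\begin{equation}\label{Gr1}
\sum_{r'\ge r}|G_{r'}|\lesssim Q^{1/2}U^{1/2}r^{-3/4}.
\end{equation}
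Furthermore, $(z-y')\wedge\omega_y=(y-y')\wedge\omega_y$, so that
\begin{equation}\label{Gr2}
|G_r\wedge\omega_y|\lesssim\frac1r\int_{r/2\le|z-y'|\le2r}\min\Big(1,\frac{|y-y'|}{|z-y'|}\Big)d\mu(y').
\end{equation}
We expand the square and use \eqref{Gr2} for the smaller scale and \eqref{Gr1} for the larger one, in the spirit of Hedberg's inequality \cite{He}. This gives
\[
\Big(\sum_rG_r\wedge\omega_y\Big)^2\lesssim Q^{1/2}U^{1/2}\int_{|z-y'|\ge h}\min\Big(1,\frac{|y-y'|}{|z-y'|}\Big)\frac{d\mu(y')}{|z-y'|^{7/4}}.
\]
Put $\ell=|y-y'|$. For $|z-y'|\ge h$, inequality \eqref{Ulow} with center $y'$ and $R=\ell+|z-y'|$ shows that
\[
U(z)\gtrsim(\ell+|z-y'|)^{-1/2}\mu(B(y',\ell)).
\]
Consequently,
\[
\int_\D\frac{dz}U\int\Big(\sum_rG_r\wedge\omega_y\Big)^2\frac{d\mu(y)}{\jb{z-y}^{1/2}}\lesssim Q^{1/2}\iint\frac{Z(y,y')}{\mu(B(y',|y-y'|))^{1/2}}\,d\mu(y)d\mu(y'),
\]
where
\[
Z(y,y')=\int_{\R^2}\min\Big(1,\frac\ell{|z-y'|}\Big)\frac{(\ell+|z-y'|)^{1/4}}{|z-y|^{1/2}|z-y'|^{7/4}}\,dz.
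\]
This integral converges at $y$, at $y'$ and at infinity. It is invariant under translations, rotations and dilations of the pair $(y,y')$, so it is an absolute constant. Finally, $\mu$ is absolutely continuous, and hence for every $y'$
\[
\int\frac{d\mu(y)}{\mu(B(y',|y-y'|))^{1/2}}=\int_0^{\mu(\D)}s^{-1/2}ds\lesssim1.
\]
This completes the proof.\hfill$\Box$

\subsection{Electric energy estimate}
We now prove Proposition \ref{propE}. For the multiplier \eqref{Y}, identities \eqref{sym1} and \eqref{sym2} give $\re\int\bar G^2\zeta_0\psi=-\int\varrho G\cdot Y$. Combining this with \eqref{vir}, \eqref{Ybd} and Lemmas \ref{lemdt} and \ref{lemalign}, we get
\[
\int\zeta_0|G|^2\le-\frac d{d\tau}\mathcal I_Y+ATK+C\big(\cR+Q^{1/2}+e^{-T}\big),\qquad|\mathcal I_Y|\lesssim\cR.
\]
Integrate against a cutoff which equals $1$ on $J_1$ and is supported in $J_2$. By \eqref{R} and Lemma \ref{lemQ},
\begin{equation}\label{Gfinal}
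\int_{J_1}\int\zeta_0|G|^2\,dzd\tau\le AT\int_{J_5}K\,d\tau+CT^{-1/960}.
\end{equation}

On $\{\Omega\ge\Lambda/4\}$ we estimate $\sE$ by \eqref{tight}. On $\{\Omega\le\Lambda/4\}$ we have $\zeta_0=1$, and we write $\sE=G+H[\varrho_1]+H[\varrho_2]+V$. By \eqref{image} and \eqref{tight},
\[
\int_{\Omega\le\Lambda}|H[\varrho_2]|^2\le\|\varrho_2\|_{L^1}^2\int_{\Omega\le\Lambda}\Omega^2\lesssim\Lambda^{-1}(1+\Lambda K)^2.
\]
Therefore
\[
\|\sE\|_{L^2}^2\le4\int\zeta_0|G|^2+C(M^2+\cR_0).
\]
Together with \eqref{R0}, \eqref{R} and \eqref{Gfinal}, this yields \eqref{key}.\hfill$\Box$

\subsection{Decay of the Morawetz type energy}
We can now state the version of Theorem \ref{thm1} on hyperboloids.
\begin{thm}\label{thmW}
There is an absolute constant $c>0$ such that every global classical solution of \eqref{VM}--\eqref{data2} satisfies $W(\tau)\le C\tau^{-c}$ for $\tau\ge\ln t_0$.
\end{thm}
\emph{Proof.} By \eqref{W}, the function $\tilde W=W+C_2e^{-\delta\tau}$ satisfies $\tilde W'\le-K$ if $C_2$ is large. Put $W_k=\tilde W(10k)$ and $T=10k+5$. Then $\int_{J_5}K\le W_k-W_{k+1}$. By monotonicity, \eqref{W} and Proposition \ref{propE}, for large $k$,
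\[
W_{k+1}\le\frac12\int_{J_1}\tilde W\,d\tau\le A_1k(W_k-W_{k+1})+C_3k^{-1/960},
\]
where $A_1$ is an absolute constant. Let $c=\min\{\frac1{960},\frac1{4A_1}\}$. If $W_k\le C_4k^{-c}$ with $C_4\ge2C_3$, then
\[
(1+A_1k)W_{k+1}\le C_4\big(A_1k+\tfrac12\big)k^{-c}\le C_4(1+A_1k)\Big(1-\frac ck\Big)k^{-c}\le C_4(1+A_1k)(k+1)^{-c}.
\]
The theorem follows by induction on $k$ and the monotonicity of $\tilde W$.\hfill$\Box$

\section{Application to the field and the particles}\label{secapp}
\subsection{Proof of Theorem \ref{thm1}}
It suffices to consider large times. The current
\[
-\mathbf T^{\mu}{}_{\lambda}\bn^\lambda-\sum_\alpha m_\alpha N_\alpha^\mu
\]
has the non-negative integrand of $W$ as its flux density through the hyperboloids. By \eqref{en}, its divergence is at most $Ce^{-\delta\tau}\nu$ per unit $d\tau dz$. Apply the divergence theorem in the region $\{\tau\ge\frac12\ln t_1,\ t\le t_1\}$. The top of this region contains the disc $\{|x|\le t_1-1\}$, hence the whole support of the current at time $t_1$. By Theorem \ref{thmW}, writing $t$ for $t_1$, we obtain
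\begin{equation}\label{flat}
\int_{|x|<t}\frac{\frac t2(|E^c|^2+|B^c|^2)-B^c\,x\cdot(E^c)^\perp}{\sqrt{t^2-|x|^2}}\,dx+\sum_\alpha\iint(w^0-m_\alpha)f_\alpha\,dvdx\lesssim(\ln t)^{-c}.
\end{equation}
The first integrand is at least $\frac14(1-|x|/t)^{1/2}(|E^c|^2+|B^c|^2)$. In the second, $w^0=m_\alpha\cosh s$, where $s$ is the distance between $\hat v$ and $x/t$ in the Klein model of the hyperbolic plane. This distance dominates the Euclidean one, so $w^0-m_\alpha\ge\frac12m_\alpha|\hat v-x/t|^2$.

It remains to estimate the free field. From $(t^2-|x|^2)\partial_t=tS-x_iL_i$, $t\partial_i=L_i-x_i\partial_t$ and \eqref{free}, we have $|\partial u|\lesssim t^{-\delta}(t-|x|)^{-1}$ for $|x|<t$. We use this bound where $t-|x|\ge t^{1-2\delta}$, and the conservation of the energy of $u$ elsewhere. This gives
\[
\int_{|x|<t}\Big(1-\frac{|x|}t\Big)^{1/2}|\partial u|^2dx\lesssim t^{-\delta}.
\]
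Thus \eqref{main} holds in the translated time. The original time is $t-t_0$. Passing to it only decreases the weight and the domain of the first integral in \eqref{main}, and it changes $x/t$ by $O(1/t)$ on the support of $f_\alpha$. Theorem \ref{thm1} is proved.\hfill$\Box$

\subsection{Proof of Theorem \ref{thm2}}
We work in the translated time and put $\epsilon=(\ln t)^{-c}$. By \eqref{flat} and the Cauchy--Schwarz inequality, replacing $\varphi(\hat v)$ by $\varphi(x/t)$ in \eqref{neutral} costs $O(\epsilon^{1/2}\|\nabla\varphi\|_{L^\infty})$. Since $\rho=\nabla\cdot E^c$, \eqref{flat} also gives
\[
\Big|\int\varphi(x/t)\rho\,dx\Big|\le\frac{\|\nabla\varphi\|_{L^\infty}}t\int|E^c|\,dx\lesssim\frac{\|\nabla\varphi\|_{L^\infty}}t\,\epsilon^{1/2}\Big(\int_{|x|<t}\Big(1-\frac{|x|}t\Big)^{-1/2}dx\Big)^{1/2}.
\]
The last integral is $O(t^2)$, and \eqref{neutral} follows.

Let $n_\alpha=\int f_\alpha\,dv$. As in Lemma \ref{lemweight}, the conservation of mass and energy gives $\|n_\alpha\|_{L^1(\R^2)}+\|n_\alpha\|_{L^{3/2}(\R^2)}\lesssim1$. Since $dv=m_\alpha^{-2}(v^0)^4d\hat v$, the set
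\[
\big\{v:\ |\hat v-x/t|\le\epsilon^{1/3},\ v^0\le\epsilon^{-1/12}\big\}
\]
has measure $O(\epsilon^{1/3})$. By \eqref{flat} and the conservation of energy, the total number of particles with momentum outside this set is $O(\epsilon^{1/12})$. Hence $n_\alpha\le C_5\epsilon^{1/3}+g$ with $\|g\|_{L^1(\R^2)}\lesssim\epsilon^{1/12}$. On the set where $n_\alpha>2C_5\epsilon^{1/3}$ we have $n_\alpha\le2g$. Using H\"older's inequality on that set, we conclude that
\[
\int_{\R^2}n_\alpha^q\,dx\lesssim\epsilon^{(q-1)/3}+\epsilon^{(3-2q)/12},\qquad1<q<3/2.
\]
This proves \eqref{density} and completes the proof of Theorem \ref{thm2}.\hfill$\Box$

\end{document}
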